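\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hH}{\widehat{H}}

\begin{document}

\title[Spectral gaps near a real polarization]{Spectral gaps near a real
polarization --- the case of fractional quantum Hall Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

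\begin{abstract}
We prove that Haldane's pseudopotential Hamiltonians have a spectral gap on
cylinders and tori of small circumference, uniformly in the length and in the
number of particles. The interaction is not truncated, and every Laughlin
filling $1/q$ is allowed. The same holds for the parent Hamiltonians of the
non-abelian Moore--Read and Read--Rezayi states, for bosons and for fermions.
The lower bound is asymptotically optimal. The proof degenerates the K\"ahler
polarization to a real one and applies a Bochner formula to configurations of
Bohr--Sommerfeld fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper a degeneration argument from geometric quantization is used to
prove a spectral gap for the model Hamiltonians of the fractional quantum Hall
effect.

A Riemann surface with a prequantum line bundle describes a charged particle in
a magnetic field, and the space of holomorphic sections is its lowest Landau
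level. A state of $N$ particles is a symmetric or antisymmetric holomorphic
section over the $N$-th power of the surface. Laughlin's states \cite{La} vanish
to order $q$ when two particles meet. Haldane \cite{Ha} found a nonnegative
two-body operator, the \emph{pseudopotential}, whose kernel consists exactly of
such sections. In the same way the non-abelian states of Moore--Read \cite{MR}
and Read--Rezayi \cite{RR} are the zero modes of $(k+1)$-body operators.

The basic problem about these operators is whether the least positive eigenvalue
stays away from zero as the system grows. This gap is the expected reason for the
incompressibility of a quantum Hall fluid; see \cite{Ro} for a mathematical
account of the conjecture.

One version of the problem fixes a small circumference for a cylinder or a torus
and lets the length and the number of particles tend to infinity. This regime goes
back to Tao and Thouless \cite{TT} and is widely used in physics
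\cite{SFLLM,BK,WS}. Jansen, Lieb and Seiler \cite{JLS} studied the Laughlin
function there rigorously. Nachtergaele, Warzel and Young \cite{NWY} proved a gap
for $q=3$ after \emph{truncating} the pseudopotential to a short range. Warzel and
Young improved the bound on the torus \cite{WY1} and treated a truncated model
with $q=2$ \cite{WY2}. These proofs rest on a description of the ground states by
tilings which is special to the truncated models, and the case of the actual
pseudopotential was left open. For the untruncated models, \cite{LNWY} compares
the charge gap with the neutral gap. We know of no gap theorem for a non-abelian
parent Hamiltonian.

Our approach comes from the work of Hattori and Yamashita \cite{HY}. They let
K\"ahler polarizations $J_s$ converge to the real polarization of a Lagrangian
fibration, and show that the low-lying eigensections of the
$\bar\partial$-Laplacian localize to the Bohr--Sommerfeld fibers. They then
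exclude small nonzero eigenvalues by a Weitzenb\"ock formula in odd degree,
following \cite{MM}, and deduce the convergence of the quantum Hilbert spaces.
A thin torus is such a degeneration. We carry out the same three steps for the
many-body problem, with estimates that do not depend on the size of the system.

To state the results, let the magnetic length be $1$, the circumference
$2\pi\sqrt{s}$, and the number of one-particle states $K$. We consider three
families of $p$-body Hamiltonians $H_s$, defined in Subsection \ref{ss:ham}:
\[
\begin{array}{lllll}
 & \text{states} & \text{particles} & p & d\\ \hline
\mathrm{(L)} & \text{Laughlin},\ q\ge2 &
 \text{bosons ($q$ even), fermions ($q$ odd)} & 2 & q\\
\mathrm{(B)} & \text{Read--Rezayi},\ k\ge1 & \text{bosons} & k+1 & 2\\
\mathrm{(F)} & \text{Read--Rezayi},\ k\ge1 & \text{fermions} & k+1 & k+2
\end{array}
\]
The filling factor is $\nu=(p-1)/d$, and $k=2$ gives the Moore--Read states.
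Let $\gamma_s>0$ be the least positive eigenvalue of the same Hamiltonian for
exactly $p$ particles on the infinite cylinder. Our main result is as follows.

\begin{thm}\label{thm:main}
Fix one of the models above. There are $s_0,C>0$, depending only on $q$ or $k$,
with the following property. Let $0<s\le s_0$, $K\ge 2d$ and $N\ge0$. Then on the
cylinder and on the torus, and for any positive coupling constants, the
$N$-particle Hamiltonian satisfies
\[
\mathrm{Spec}(H_s)\subset\{0\}\cup[\gamma_s',\infty),\qquad
\gamma_s':=(1-Ce^{-1/s})\gamma_s>0 .
\]
\end{thm}

Thus adding particles lowers the $p$-particle gap by at most a factor
$1-O(e^{-1/s})$. In particular the bound is asymptotically optimal as $s\to0$.

The one-particle states are indexed by the Bohr--Sommerfeld fibers. Call a
configuration of particles on these fibers \emph{admissible} if any $d$
consecutive fibers carry at most $p-1$ particles. Our second result describes the
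kernel and gives the incompressibility.

\begin{thm}\label{thm:kernel}
Under the assumptions of Theorem \ref{thm:main} the following hold.
\begin{enumerate}
\item The dimension of $\mathrm{Ker}\,H_s$ is the number of admissible
configurations. For fixed $N$ and $K$, the projection onto $\mathrm{Ker}\,H_s$
converges as $s\to0$ to the projection onto their span.
\item On the torus, $\mathrm{Ker}\,H_s\ne0$ if and only if
$N\le N_*:=\lfloor\nu K\rfloor$. For fermions and $N>N_*$ we have
$H_s\ge\gamma_s'\lceil (N-N_*)/p\rceil$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:plateau}
Under the same assumptions, consider a fermionic model on the torus and a chemical
potential $0<\lambda<\gamma_s'/p$. The ground states of $H_s-\lambda N$ on the
whole Fock space are the zero modes with $N_*$ particles, and the gap above them
is at least $\min\{\lambda,\gamma_s'-p\lambda\}$.
\end{cor}

The counting in Theorem \ref{thm:kernel} is well known (see \cite{FJMM,BH}); the
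energy bounds are the new part. We do not prove the gap conjecture in the
isotropic limit, where the circumference also tends to infinity. We recall a
recent announcement of a gap for $q=3$ on the round sphere, which we have not been
able to verify. Nothing below depends on it.

Here is the idea of the proof. The operator $H_s$ is bounded below by a multiple
of $\hH_s=\sum_\br B_\br^*B_\br$, where $B_\br$ is close to the monomial which
removes $p$ particles from a forbidden cluster $\br$ of Bohr--Sommerfeld fibers.
The limit $\hH_0$ is a classical Hamiltonian with gap $1$. This does not give a
gap for $\hH_s$. The perturbation grows with the volume, the kernel of $\hH_0$ on
the Fock space is exponentially large, and a general perturbation of the $B_\br$
would turn part of it into small positive eigenvalues.

We therefore pass from a state $\psi$ to the family $\phi_\br=B_\br\psi$, which
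plays the role of a $1$-form. A Bochner formula writes $\|\hH_s\psi\|^2$ as a
nonnegative term plus a curvature term. The curvature term is a local quadratic
form in $\phi$, so it can be compared with its limit uniformly in the volume. The
limit is positive on families which satisfy the relations between the monomials.
The main point is that $\phi$ satisfies these relations up to a small local error.
This follows from a division algorithm and from the existence of sufficiently many
exact zero modes.

Proving a gap by squaring the Hamiltonian is a classical method \cite{Kn,FNW}, and
Bochner identities for particle systems appear in \cite{BCDP}. The algebraic input
is a Gr\"obner basis property, which underlies the counting of zero modes and was
made explicit for the model (B) in \cite{BMS}. What we add is a quantitative form
of this property near the real polarization, and its use in the Bochner formula.

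Section \ref{sec:set} defines the models. Section \ref{sec:loc} contains the
localization and the division algorithm. Theorem \ref{thm:main} is proved in
Section \ref{sec:gap}, and Theorem \ref{thm:kernel} in Section \ref{sec:conv}.
Section \ref{sec:ex} gives examples.

\section{Settings}\label{sec:set}

Throughout, $C$ and the constants in $O(\cdot)$ depend only on $q$ or $k$, and may
change from line to line. Inner products are linear in the second variable.

\subsection{Polarizations and Bohr--Sommerfeld fibers}

Let $X=\R\times(\R/2\pi\Z)$, with coordinates $(x,\theta)$ and symplectic form
$dx\wedge d\theta$. The trivial line bundle with connection
$d-\sqrt{-1}\,x\,d\theta$ is a prequantum bundle. The projection to $x$ is a
Lagrangian fibration, whose Bohr--Sommerfeld fibers are the circles $x=m\in\Z$.
The metrics
\[
g_s=s^{-1}dx^2+s\,d\theta^2
\]
define K\"ahler polarizations which converge to the real one as $s\to0$. Put
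$w=e^{x/s+\sqrt{-1}\theta}$. The holomorphic $L^2$-sections have the orthonormal
basis
\begin{equation}\label{eq:orb}
\varphi_m=c_s\,e^{\sqrt{-1}m\theta-(x-m)^2/2s}
=c_s\,e^{-x^2/2s}\,e^{-m^2/2s}\,w^m,\qquad m\in\Z,
\end{equation}
where $c_s=(4\pi^3s)^{-1/4}$. We call $\varphi_m$ an \emph{orbital}. It is a
Gaussian concentrated on the $m$-th Bohr--Sommerfeld fiber.

Let $a_m$ be the bosonic or fermionic annihilation operator of $\varphi_m$, and
$n_m=a_m^*a_m$. We consider two systems with $K\ge2d$ orbitals.
\begin{itemize}
\item \emph{The cylinder.} We keep $\varphi_1,\dots,\varphi_K$ and put $a_m=0$ for
all other $m$.
\item \emph{The torus.} We divide by the magnetic translation $x\mapsto x+K$. The
orbitals are the periodizations of the $\varphi_m$, and $a_{m+K}=a_m$.
\end{itemize}
In both cases the $N$-particle space is finite dimensional.

\subsection{The Hamiltonians}\label{ss:ham}

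For $\bm\in\Z^p$ put
\[
\Sigma(\bm)=\sum_i m_i,\qquad W(\bm)=\sum_i m_i^2-\Sigma(\bm)^2/p .
\]
Define a space $\mathcal P$ of translation invariant polynomials in $\bm$ by
\begin{align*}
\mathrm{(L)}\quad&\mathcal P=\mathrm{span}\{(m_2-m_1)^l;\ 0\le l\le q-2,\
 l\equiv q \bmod 2\},\\
\mathrm{(B)}\quad&\mathcal P=\C,\qquad\qquad
\mathrm{(F)}\quad\mathcal P=\C\cdot\textstyle\prod_{i<j}(m_j-m_i).
\end{align*}
For $P\in\mathcal P$ and $M\in\Z$ put
\begin{equation}\label{eq:Q}
Q_{P,M}=\sum_{\bm\in\Z^p,\ \Sigma(\bm)=M}P(\bm)\,e^{-W(\bm)/2s}\,
a_{m_1}\cdots a_{m_p}.
\end{equation}
Choose any basis $\{P_l\}$ of $\mathcal P$, possibly depending on $s$, and define
\[
H_s=\sum_M\sum_l Q_{P_l,M}^*\,Q_{P_l,M}.
\]
Here $M$ runs over $\Z$ on the cylinder and over $\Z/pK\Z$ on the torus. The
coupling constants are absorbed in the choice of the basis.

These are the standard parent Hamiltonians in second quantized form
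\cite{SFLLM,LPT}. Haldane's pseudopotential is obtained in (L) by taking for $P_l$
a positive multiple of the $l$-th Hermite polynomial in $(m_2-m_1)/\sqrt{2s}$. The
models (B) and (F) penalize the least possible relative angular momentum of $k+1$
particles. The truncated models of \cite{NWY,WY1,WY2} keep only the first few
terms of \eqref{eq:Q}.

\subsection{Bohr--Sommerfeld configurations}

Let $\mathcal C_n$ be the set of nondecreasing $n$-tuples of integers for bosons,
and of strictly increasing ones for fermions. For $\bm\in\mathcal C_n$ we write
$\bm!$ for the product of the factorials of the multiplicities of its entries.

\begin{dfn}
A \emph{cluster} is an element $\br\in\mathcal C_p$ with $r_p-r_1<d$. An element of
$\mathcal C_n$ is \emph{admissible} if it contains no cluster.
\end{dfn}

Up to translation there are only finitely many clusters.

\begin{lem}\label{lem:cluster}
Fix $M\in\Z$.
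\begin{enumerate}
\item Every function on the set of clusters with sum $M$ is the restriction of a
unique element of $\mathcal P$.
\item Suppose that $\br,\bm\in\mathcal C_p$ have sum $M$, and that $\br$ is a
cluster while $\bm$ is not. Then $m_1\le r_1$, $m_p\ge r_p$ and
$W(\bm)\ge W(\br)+2$.
\end{enumerate}
\end{lem}

\begin{proof}
In (L), a cluster with sum $M$ is determined by $j=r_2-r_1$. We have
$j\equiv M \bmod 2$ and $0\le j<q$, with $j\ne0$ for odd $q$. This leaves
$\lfloor q/2\rfloor$ values. The elements of $\mathcal P$ are the polynomials of
degree $<\lfloor q/2\rfloor$ in $j^2$, multiplied by $j$ for odd $q$. So (1) is
Lagrange interpolation. In (B) the only cluster with sum $M$ is the tuple whose
entries differ by at most one. Subtracting $(0,1,\dots,k)$ reduces (F) to (B), and
the generator of $\mathcal P$ does not vanish on $\mathcal C_p$. This proves (1).

By these descriptions, $m_1+\dots+m_i\le r_1+\dots+r_i$ for all $i$ in each model.
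So $\bm$ majorizes $\br$, and $\bm\neq\br$. Hence $m_1\le r_1$, $m_p\ge r_p$ and
$\sum m_i^2>\sum r_i^2$. Both sums of squares are congruent to $M$ modulo $2$,
which gives (2).
\end{proof}

\section{Localization to Bohr--Sommerfeld configurations}\label{sec:loc}

\subsection{A local estimate}

Let $\xi_m$, $m\in\Z$, be commuting variables for bosons and anticommuting ones for
fermions, and put $\xi^\bm=\xi_{m_1}\cdots\xi_{m_n}$. Let $\mathcal A_n$ be the
Banach space of sums $f=\sum_{\bm\in\mathcal C_n}f(\bm)\xi^\bm$ such that
\[
\|f\|_y:=\sum_{\bm}|f(\bm)|\,e^{\sum_i|m_i-y|}<\infty .
\]
Here $y\in\Z$, and the space does not depend on $y$. We have
$\|fg\|_y\le\|f\|_y\|g\|_y$, with equality for monomials whose product is nonzero.
The rule $\rho(\xi_m)=a_m$ extends to a multiplicative map $\rho$, since the
resulting series converge absolutely on each $N$-particle space. In this way the
algebra can be done once on $\Z$, and applied to both geometries.

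Let $F_{P,M}\in\mathcal A_p$ be the sum \eqref{eq:Q} with $\xi_m$ in place of
$a_m$. For a cluster $\br$, let $P_\br\in\mathcal P$ be equal to $1$ at $\br$ and
to $0$ at the other clusters with the same sum. Put
\[
f_\br=\frac{\br!}{p!}\,e^{W(\br)/2s}F_{P_\br,\Sigma(\br)}
=\xi^\br+\sum_\bm b_\br(\bm)\,\xi^\bm .
\]
The last sum is over the $\bm\in\mathcal C_p$ with $\Sigma(\bm)=\Sigma(\br)$ which
are not clusters, and
\[
b_\br(\bm)=\frac{\br!}{\bm!}\,P_\br(\bm)\,e^{-(W(\bm)-W(\br))/2s}.
\]

\begin{lem}\label{lem:tail}
There is $C_0$ such that, for $0<s\le1$ and $\eps:=C_0e^{-1/s}$,
\begin{equation}\label{eq:tail}
\sum_\bm|b_\br(\bm)|\,e^{\sum_i|m_i-r_i|}\le\eps
\end{equation}
for all clusters $\br$. In particular $\|f_\br-\xi^\br\|_y\le\eps\|\xi^\br\|_y$ for
all $y$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:cluster}(2), $u=W(\bm)-W(\br)\ge2$, so
$e^{-u/2s}\le e^{-1/s}e^{1-u/2}$. The form $W$ is positive definite on
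$\{\Sigma=0\}$. Hence the left side of \eqref{eq:tail} is at most $e^{-1/s}$ times
a convergent sum, which depends only on the translation class of $\br$. The last
claim follows from the triangle inequality.
\end{proof}

From now on $s_0\le1$ is so small that $\eps\le1/2$, and we decrease it further
when necessary. Define
\[
A_\br=\rho(\xi^\br)/\sqrt{\br!},\qquad B_\br=\rho(f_\br)/\sqrt{\br!}.
\]
On the cylinder, let $R$ be the set of clusters contained in $\{1,\dots,K\}$. For
any other cluster $B_\br=0$, by Lemma \ref{lem:cluster}(2). On the torus, $B_\br$
is unchanged when $\br$ is translated by $K$, and we let $R$ be the set of clusters
with $1\le r_1\le K$. Put
\[
\hH_s=\sum_{\br\in R}B_\br^*B_\br,\qquad \hH_0=\sum_{\br\in R}A_\br^*A_\br .
\]

\begin{prop}\label{prop:compare}
We have $\gamma_s>0$, $\mathrm{Ker}\,H_s=\mathrm{Ker}\,\hH_s$ and
$H_s\ge(1-C\eps)\gamma_s\hH_s$.
\end{prop}

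\begin{proof}
By Lemma \ref{lem:cluster}(1), for each $M$ there is an invertible square matrix
$S^M$, depending only on $M$ modulo $p$, such that
\[
F_{P_l,M}=\sum_{\Sigma(\br)=M}S^M_{l\br}\,f_\br/\sqrt{\br!}.
\]
Thus the kernels agree, and $H_s\ge t^2\hH_s$, where $t$ is the least singular
value of the matrices $S^M$.

Now consider $p$ particles on the infinite cylinder, and let $\Omega$ be the
vacuum. On the span of the configurations with sum $M$, the Hamiltonian is
$\sum_l v_l\langle v_l,\cdot\rangle$ with $v_l=Q_{P_l,M}^*\Omega$. Its nonzero
eigenvalues are those of the Gram matrix of the $v_l$. This matrix is
$S^MG(S^M)^*$, where
$G_{\br\br'}=\langle B_\br^*\Omega,B_{\br'}^*\Omega\rangle
=\delta_{\br\br'}+O(\eps)$. Hence $\gamma_s=(1+O(\eps))t^2$.
\end{proof}

\subsection{Exact zero modes}

For $\bu\in\Z^n$ let $\Pi(\bu)$ be the convex hull of the permutations of $\bu$. We
use the following standard facts.

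\begin{fact}\label{fact:newton}
The Newton polytope of a product of Laurent polynomials is the sum of their Newton
polytopes. If $\bu$ and $\bv$ are nondecreasing, then
$\Pi(\bu)+\Pi(\bv)=\Pi(\bu+\bv)$.
\end{fact}

The polynomials in the next lemma are well known. The symmetrization used for (B)
is that of \cite{CGT}.

\begin{lem}\label{lem:zero}
Let $n\ge p$ and let $\bm\in\mathcal C_n$ be admissible. There is a Laurent
polynomial $\Psi(w_1,\dots,w_n)$, symmetric for bosons and antisymmetric for
fermions, such that
\begin{enumerate}
\item $\Psi$ vanishes along $w_1=\dots=w_p$ to an order greater than the degree of
every $P\in\mathcal P$;
\item the Newton polytope of $\Psi$ is $\Pi(\bm)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta=\prod_{i<j}(w_j-w_i)$. Its Newton polytope is $\Pi(\delta)$, where
$\delta=(0,1,\dots,n-1)$. In (L) the tuple $\bm-q\delta$ is nondecreasing, and we
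take $\Psi=\Delta^q\sum_{\tau\in\mathfrak S_n}w^{\tau(\bm-q\delta)}$. This makes
sense for all $n\geq1$. For $q=2$ the coefficients at the vertices are positive.

In (B) we have $m_{i+k}-m_i\ge2$. Divide the indices $i$ into $k$ classes modulo
$k$. The entries of each class are admissible for (L) with $q=2$. Multiply the $k$
corresponding polynomials, each in its own variables, and symmetrize. All exponents
lie in $\Pi(\bm)$. The vertices of $\Pi(\bm)$ receive only positive contributions,
so (2) holds. If $k+1$ variables coincide, then in each term two of them belong to
the same class, so (1) holds.

In (F) the tuple $\bm-\delta$ is admissible for (B). We multiply the corresponding
polynomial by $\Delta$. The order of vanishing is then at least $\binom p2+1$.
\end{proof}

\subsection{Division with bounds}

\begin{prop}\label{prop:div}
Let $g$ be a finite linear combination of products $\xi^\bu f_\br$, with
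$\bu\in\mathcal C_h$ and $\br$ a cluster. For every $y\in\Z$ there are
$g_\bt\in\mathcal A_h$, indexed by the clusters $\bt$, such that
\[
g=\sum_\bt g_\bt f_\bt,\qquad
\sum_\bt\|g_\bt\|_y\,\|\xi^\bt\|_y\le2\|g\|_y .
\]
\end{prop}

The point is that the bound involves the norm of $g$ after all cancellations.

\begin{proof}
Put $n=p+h$. A monomial of $g$ which is not admissible can be written as
\[
\pm\xi^{\bv}\xi^\bt=\pm\xi^{\bv}f_\bt\mp\xi^{\bv}(f_\bt-\xi^\bt)
\]
for some cluster $\bt$. Doing this for each such monomial, we get
$g=\sum_\bt g^1_\bt f_\bt+g^1_0+g'$. Here $g_0^1$ is the admissible part of $g$,
and by Lemma \ref{lem:tail}
\[
\sum_\bt\|g^1_\bt\|_y\|\xi^\bt\|_y+\|g^1_0\|_y\le\|g\|_y,\qquad
\|g'\|_y\le\eps\|g\|_y .
\]
We repeat this with $g'$, and so on. As $\eps\le1/2$, summing gives
$g=\sum_\bt g_\bt f_\bt+g_0$ with the required bound, where
$g_0\in\mathcal A_n$ contains only admissible monomials.

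It remains to show that $g_0=0$. If not, choose $\bm$ with $g_0(\bm)\ne0$ and with
$\sum m_i^2$ minimal. Let $\Psi=\sum_{\bu\in\Z^n}\Psi_\bu w^\bu$ be given by Lemma
\ref{lem:zero}, and define
\[
\ell(\xi_{u_1}\cdots\xi_{u_n})=e^{\sum_i u_i^2/2s}\,\Psi_\bu .
\]
This is well defined by the symmetry of $\Psi$. It is a continuous functional on
$\mathcal A_n$, since it vanishes on all but finitely many monomials. For
$\bv\in\mathcal C_h$ we have
\[
\ell(F_{P,M}\,\xi^\bv)=e^{M^2/2ps+\sum_i v_i^2/2s}
\sum_{\bu\in\Z^p,\ \Sigma(\bu)=M}P(\bu)\,\Psi_{(\bu,\bv)} .
\]
The last sum is a coefficient of the restriction of
$P(w_1\partial_{w_1},\dots,w_p\partial_{w_p})\Psi$ to $w_1=\dots=w_p$. It vanishes
by Lemma \ref{lem:zero}(1). So $\ell$ vanishes on $g$ and on every $g_\bt f_\bt$,
and therefore $\ell(g_0)=0$.

On the other hand, the maximum of $\sum u_i^2$ on $\Pi(\bm)$ is attained only at
the permutations of $\bm$. By Lemma \ref{lem:zero}(2) and the choice of $\bm$ we
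get $\ell(g_0)=g_0(\bm)\,\ell(\xi^\bm)\ne0$, a contradiction.
\end{proof}

\section{The spectral gap}\label{sec:gap}

In this section $\psi$ is an $N$-particle state, and $\phi_\bt=B_\bt\psi$ for every
cluster $\bt$. We write
\[
\|\phi\|^2=\sum_{\br\in R}\|\phi_\br\|^2=\langle\psi,\hH_s\psi\rangle,\qquad
\mathcal E(\phi)=\sum_{\br\in R}\langle\phi_\br,\hH_s\phi_\br\rangle\ge0 .
\]

\subsection{A Bochner formula}

Put $\sigma=1$ for bosons and $\sigma=(-1)^p$ for fermions. For operators $B,B'$ of
degree $p$ in the $a_m$ we have $BB'=\sigma B'B$, and we write
$[B',B^*]=B'B^*-\sigma B^*B'$.

\begin{lem}\label{lem:bochner}
We have $\|\hH_s\psi\|^2=\mathcal E(\phi)+\mathcal R(\phi)$, where
\[
\mathcal R(\phi)=\sum_{\br,\br'\in R}
\langle\phi_{\br'},[B_{\br'},B_\br^*]\phi_\br\rangle .
\]
\end{lem}

\begin{proof}
Since $\hH_s\psi=\sum_\br B_\br^*\phi_\br$, we have
\[
\|\hH_s\psi\|^2=\mathcal R(\phi)
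+\sigma\sum_{\br,\br'}\langle B_\br\phi_{\br'},B_{\br'}\phi_\br\rangle .
\]
Now use $\sigma B_\br\phi_{\br'}=\sigma B_\br B_{\br'}\psi=B_{\br'}\phi_\br$.
\end{proof}

\subsection{Estimates for the error terms}

The bosonic operators are not bounded uniformly in $N$, so we use the norm
\[
\|\chi\|_*=\max_j\|(1+n_j)^{p/2}\chi\| .
\]
A \emph{word} of length $h$ is a product of $h$ operators of the form $a_j$ or
$a_j^*$.

\begin{lem}\label{lem:words}
\begin{enumerate}
\item If $T$ is a word of length at most $p$, then $\|T\chi\|\le C\|\chi\|_*$. If
its length is at most $2p$, then
$|\langle\chi',T\chi\rangle|\le C\|\chi'\|_*\|\chi\|_*$.
\item For fermions $\|\chi\|_*\le C\|\chi\|$. For bosons
$\|\chi\|_*^2\le C(\|\chi\|^2+\langle\chi,\hH_s\chi\rangle)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $T$ have length at most $p$, with letters at the orbitals
$j_1,j_2,\dots$. Then $T^*T$ is diagonal in the occupation number basis, and
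$T^*T\le C\prod_i(1+n_{j_i})\le C\sum_i(1+n_{j_i})^p$. This gives the first claim.
The second follows by cutting the word in two.

(2) For fermions $n_j\le1$. For bosons let $j\in\{1,\dots,K\}$ attain the maximum.
The tuple $\br=(j,\dots,j)$ is in $R$, and $(1+n_j)^p\le C(1+A_\br^*A_\br)$. By (1)
and \eqref{eq:tail},
\[
\|\chi\|_*\le C\|\chi\|+C\|A_\br\chi\|
\le C\|\chi\|+C\|B_\br\chi\|+C\eps\|\chi\|_* .
\]
For small $s_0$ the last term is absorbed into the left side.
\end{proof}

Put
\[
Y=\sum_{\br\in R}\|\phi_\br\|_*^2,\qquad
\Phi_y=\sum_\bt e^{-|t_1-y|}\|\phi_\bt\|_*,
\]
where $\bt$ runs over all clusters in $\Z$. Recall that $\phi_\bt$ vanishes for
$\bt\notin R$ on the cylinder, and is periodic on the torus. The Cauchy--Schwarz
inequality gives in both cases
\begin{equation}\label{eq:Phi}
\sum_{y=1}^K\Phi_y^2\le CY .
\end{equation}

\begin{lem}\label{lem:relation}
Let $g$ be as in Proposition \ref{prop:div}, with $h\le p$. Then
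$\|\rho(g)\psi\|\le C\|g\|_y\Phi_y$. For every word $T$ of length at most $2p-h$,
\[
|\langle\rho(g)\psi,T\chi\rangle|\le C\|g\|_y\,\Phi_y\,\|\chi\|_* .
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:div},
$\rho(g)\psi=\sum_\bt\sqrt{\bt!}\,\rho(g_\bt)\phi_\bt$. Each $\rho(g_\bt)$ is a
combination of words of length $h$. The absolute values of its coefficients have
sum at most $\|g_\bt\|_y\le2\|g\|_ye^{-|t_1-y|}$. Now apply Lemma
\ref{lem:words}(1).
\end{proof}

\subsection{Positivity of the curvature term}

\begin{prop}\label{prop:curv}
We have $\mathcal R(\phi)\ge\|\phi\|^2-C\eps Y$.
\end{prop}

\begin{proof}
\emph{Step 1. Passing to the monomials.} Put
\[
\kappa_{\br'\br}=\mathrm{Re}\,
\langle\phi_{\br'},[A_{\br'},A_\br^*]\phi_\br\rangle .
\]
Expand $[B_{\br'},B_\br^*]$ into the terms $[\rho(\xi^{\bm'}),\rho(\xi^\bm)^*]$. Such
a term vanishes unless $\bm$ and $\bm'$ share an orbital. In that case
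\[
\mathrm{dist}(r_1,r_1')\le2d+\sum_i|m_i-r_i|+\sum_i|m_i'-r_i'|,
\]
where the distance is taken in $\Z$ or in $\Z/K\Z$. By \eqref{eq:tail} and Lemma
\ref{lem:words}(1), the terms other than $[A_{\br'},A_\br^*]$ contribute at most
\[
C\eps\,e^{-\mathrm{dist}(r_1,r_1')}\|\phi_{\br'}\|_*\|\phi_\br\|_* .
\]
Summing over $\br$ and $\br'$, we obtain
\begin{equation}\label{eq:step1}
\mathcal R(\phi)\ge\sum_{\br,\br'\in R}\kappa_{\br'\br}-C\eps Y .
\end{equation}
Moreover $\kappa_{\br'\br}=0$ unless $\br$ and $\br'$ share an orbital.

\emph{Step 2. Overlapping clusters.} Fix $\br,\br'\in R$ sharing an orbital,
possibly equal, and put $y=r_1$. On the torus we translate $\br'$ by a multiple of
$K$ so that it meets $\br$ in $\Z$. Since $K\ge2d$, distinct integers in
$\br\cup\br'$ then label distinct orbitals.

Let $\bc\neq\emptyset$ be the common part of $\br$ and $\br'$, counted with
multiplicities. Let $\bu$ and $\bv$ be the remaining parts. They are disjoint and
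have the same size $h<p$. The number $\kappa_{\br'\br}$ is unchanged if we change
the signs of both $\xi^\br$ and $f_\br$, or of both $\xi^{\br'}$ and $f_{\br'}$. So
we may assume $\xi^\br=\xi^\bc\xi^\bu$ and $\xi^{\br'}=\xi^\bc\xi^\bv$. Put
\[
Z=\rho(\xi^\bc),\qquad U=\rho(\xi^\bu),\qquad V=\rho(\xi^\bv),
\]
and let $\eta=1$ for bosons and $\eta=(-1)^h$ for fermions. The commutation
relations give
\begin{equation}\label{eq:D}
(ZV)(ZU)^*=\eta\,U^*DV .
\end{equation}
For fermions $D=ZZ^*$. For bosons
\[
D=\prod_j\prod_{i=1}^{\alpha_j}(n_j+\beta_j+i)\ \ge\ ZZ^*,
\]
where $\alpha_j$ is the multiplicity of $j$ in $\bc$ and $\beta_j$ is its
multiplicity in $\bu\cup\bv$. Indeed, \eqref{eq:D} can be checked at each orbital
separately, using $a^\alpha a^{*\alpha}=(n+1)\cdots(n+\alpha)$ and the disjointness
of $\bu$ and $\bv$. With $E=D-\eta\sigma Z^*Z$ we get
\begin{equation}\label{eq:comm}
[A_{\br'},A_\br^*]=\frac{\eta}{\sqrt{\br!\,\br'!}}\,U^*EV .
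\end{equation}

We have $\xi^\bv\xi^\br=\eta\,\xi^\bu\xi^{\br'}$. So the leading terms cancel in
\[
g=\xi^\bv f_\br-\eta\,\xi^\bu f_{\br'},
\]
and $\|g\|_y\le C\eps$ by Lemma \ref{lem:tail}. Also
\[
\rho(g)\psi=\sqrt{\br!}\,V\phi_\br-\eta\sqrt{\br'!}\,U\phi_{\br'} .
\]
We use this to eliminate $U\phi_{\br'}$ after inserting \eqref{eq:comm} into
$\kappa_{\br'\br}$. The operator $EV$ is a bounded combination of words of length
at most $2p-h$, and $\|\phi_\br\|_*\le\Phi_y$. Hence Lemma \ref{lem:relation} gives
\begin{equation}\label{eq:step2}
\kappa_{\br'\br}=\frac1{\br'!}\langle V\phi_\br,EV\phi_\br\rangle
+O(\eps\Phi_y^2).
\end{equation}

\emph{Step 3. The sign.} For bosons, Wick ordering writes $ZZ^*$ as a sum of
nonnegative operators, two of which are $Z^*Z$ and the constant $\bc!$. Thus
$E\ge ZZ^*-Z^*Z\ge\bc!$.

For fermions,
\[
E\ge\prod_{j\in\bc}(1-n_j)-\prod_{j\in\bc}n_j\ge1-2\sum_{j\in\bc}n_j .
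\]
For $j\in\bc$ we have $\xi_j\xi^\br=0$, so $\|\xi_jf_\br\|_y\le C\eps$. Lemma
\ref{lem:relation} gives $\|a_jV\phi_\br\|\le\|a_j\phi_\br\|\le C\eps\Phi_y$.

In both cases \eqref{eq:step2} yields
\[
\kappa_{\br'\br}\ge\frac{\bc!}{\br'!}\|V\phi_\br\|^2-C\eps\Phi_{r_1}^2 .
\]
The first term on the right is nonnegative, and it equals $\|\phi_\br\|^2$ when
$\br'=\br$. For each value of $r_1$ there are at most $C$ overlapping pairs
$(\br,\br')$. The claim now follows from \eqref{eq:step1} and \eqref{eq:Phi}.
\end{proof}

\subsection{Proof of the main theorem}

By Lemma \ref{lem:words}(2), we have $Y\le C\|\phi\|^2$ for fermions and
$Y\le C(\|\phi\|^2+\mathcal E(\phi))$ for bosons. Together with Lemma
\ref{lem:bochner} and Proposition \ref{prop:curv}, this proves the following.

\begin{thm}\label{thm:ineq}
For $0<s\le s_0$, $K\ge2d$, and every state $\psi$ with any number of particles,
\begin{align*}
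\|\hH_s\psi\|^2&\ge(1-C\eps)\langle\psi,\hH_s\psi\rangle+\mathcal E(\phi)
&&\text{for fermions},\\
\|\hH_s\psi\|^2&\ge(1-C\eps)\big(\langle\psi,\hH_s\psi\rangle+\mathcal E(\phi)\big)
&&\text{for bosons}.
\end{align*}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $s_0$ so small that $C\eps\le1/2$. As $\mathcal E(\phi)\ge0$, Theorem
\ref{thm:ineq} applied to eigenvectors gives
\begin{equation}\label{eq:gaphat}
\mathrm{Spec}(\hH_s)\subset\{0\}\cup[1-C\eps,\infty).
\end{equation}
By Proposition \ref{prop:compare}, $H_s$ has the same kernel as $\hH_s$, and
$H_s\ge(1-C\eps)^2\gamma_s$ on its orthogonal complement. Since
$\eps=C_0e^{-1/s}$, this is the assertion.
\end{proof}

\section{Convergence of the ground state spaces}\label{sec:conv}

\begin{proof}[Proof of Theorem \ref{thm:kernel}]
(1) Fix $N$ and $K$, and identify the $N$-particle spaces for different $s$ by
means of the occupation number basis. Then $\hH_s$ is a continuous family of
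matrices for $s\in[0,s_0]$, by the formula for $b_\br$ and Lemma \ref{lem:tail}.
The matrix $\hH_0$ is diagonal with nonnegative integer entries, and its kernel is
spanned by the admissible configurations. By \eqref{eq:gaphat}, no $\hH_s$ has an
eigenvalue in $(0,1/2)$. Therefore the projection onto
$\mathrm{Ker}\,\hH_s$ is continuous on $[0,s_0]$, and its rank is constant. For
$s>0$ this kernel equals $\mathrm{Ker}\,H_s$.

(2) Summing the admissibility condition over the $K$ cyclic intervals of length $d$
gives $dN\le(p-1)K$, that is, $N\le N_*$. Conversely, let $1\le N\le N_*$ and
$m_i=\lfloor iK/N\rfloor$ for $i\in\Z$. Then $m_{i+N}=m_i+K$ and
$m_{i+p-1}-m_i\ge d$. For fermions the $m_i$ are distinct, as $\nu<1$. So an
admissible configuration exists, and the first claim follows from (1).

Now consider fermions, and let $E_N$ be the least eigenvalue of $\hH_s$ on $N$
particles. If $N>N_*$, then $E_N>0$, and in particular $N\ge p$. For a unit
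eigenvector $\psi$ with eigenvalue $E_N$, the states $\phi_\br$ have $N-p$
particles. Hence $\mathcal E(\phi)\ge E_{N-p}\|\phi\|^2=E_{N-p}E_N$, and Theorem
\ref{thm:ineq} gives
\[
E_N\ge E_{N-p}+1-C\eps .
\]
By induction $E_N\ge(1-C\eps)\lceil(N-N_*)/p\rceil$. We conclude by Proposition
\ref{prop:compare}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:plateau}]
Consider $H_s-\lambda(N-N_*)$. For $N<N_*$ it is at least $\lambda$. For $N=N_*$ it
has a nonzero kernel, and the rest of its spectrum lies in $[\gamma_s',\infty)$.
For $N>N_*$ it is at least $(\gamma_s'-p\lambda)\lceil(N-N_*)/p\rceil$.
\end{proof}

\section{Examples}\label{sec:ex}

If $\mathcal P$ is spanned by a single polynomial $P$, the proof of Proposition
\ref{prop:compare} shows that
\begin{equation}\label{eq:gamma}
\gamma_s=p!\,\min_M\sum_{\bm\in\Z^p,\ \Sigma(\bm)=M}|P(\bm)|^2e^{-W(\bm)/s}.
\end{equation}
Suppose also that we are on the torus, that $d$ divides $K$, and that $N=\nu K$.
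Then every interval of length $d$ carries exactly $p-1$ particles of an admissible
configuration. So the admissible configurations are $d$-periodic.

\subsection{Laughlin states}

On the thin torus with $K=qN$ and $N\ge2$, the pseudopotential has exactly $q$
ground states. They are separated from the rest of the spectrum by at least
$\gamma_s'$, for every $N$. For $q=3$ and $P=m_2-m_1$, formula \eqref{eq:gamma}
gives $\gamma_s=16e^{-2/s}(1+o(1))$ as $s\to0$. This is the Hamiltonian whose
truncation is studied in \cite{NWY,WY1}. The case $q=2$ is the contact interaction
of bosons, whose truncation is studied in \cite{WY2}.

\subsection{Moore--Read and Read--Rezayi states}

Under the same conditions on $K$ and $N$, the model (B) has $k+1$ ground states and
the model (F) has $\binom{k+2}{2}$, again with a uniform gap. For the fermionic
Moore--Read state, the six ground states converge to the span of the translates of
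the patterns $1010\cdots$ and $1100\cdots$. With $P=\prod_{i<j}(m_j-m_i)$, the
minimum in \eqref{eq:gamma} comes from the clusters $(0,1,3)$ and $(0,2,3)$ for
small $s$, and $\gamma_s=1296\,e^{-14/(3s)}(1+o(1))$.

\begin{rem}
The estimate \eqref{eq:tail} is the only source of smallness in the proof. It fails
when $s$ is large, and our argument gives no information in that range. Lemma
\ref{lem:bochner} and Lemma \ref{lem:zero} hold for every $s$.
\end{rem}

\end{document}
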